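\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{exa}[prop]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tc}{\tilde{c}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Closed geodesics on non-aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every closed manifold which is not aspherical, a $C^r$-generic Riemannian metric has infinitely many geometrically distinct closed geodesics, for $2\le r\le\infty$. When the fundamental group has infinitely many conjugacy classes, this holds for an open and dense set of metrics. If in addition some higher homotopy group has non-trivial invariants or coinvariants, it holds for all metrics. As a consequence, generic existence on all closed manifolds of dimension at least two would follow from a conjecture of Juan-Pineda and Leary in group theory.
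\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Every closed Riemannian manifold of dimension at least two is conjectured to carry infinitely many closed geodesics. Here and below, closed geodesics are counted up to geometric equivalence, and manifolds are connected. The conjecture is open even for generic metrics.

For simply connected manifolds the generic statement is known. The theorems of Gromoll--Meyer \cite{GM69} and Vigu\'e-Poirrier--Sullivan \cite{VS76} cover all metrics unless the rational cohomology ring has a single generator. In the remaining case generic metrics were treated by Klingenberg--Takens \cite{KT72}, Hingston \cite{Hi84} and Rademacher \cite{Ra94}. The recent preprints \cite{OAI,CDZ} announce the conjecture for all metrics on spheres and on the other simply connected compact rank-one symmetric spaces. We do not use them.

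When the fundamental group is infinite, one can minimize length in each free homotopy class. This gives infinitely many closed geodesics unless $\pi_1(M)$ is covered by the conjugates of finitely many cyclic subgroups. There are finitely generated groups of this kind far from $\Z$ \cite{Gu86}, and finitely presented ones have not been ruled out. The known theorems therefore carry extra hypotheses. Bangert--Hingston \cite{BH84} treat all metrics when $\pi_1(M)=\Z$ and $\dim M\ge2$; see \cite{Ta85,RT22,FP26} for further classes of manifolds. Generic metrics are treated by Ballmann--Thorbergsson--Ziller \cite{BTZ81} when two different positive powers of a non-trivial element are conjugate, and by Contreras--Mazzucchelli \cite{CM24} when $b_1(M)>0$. The closing lemma for Riemannian metrics is, to our knowledge, available only in the $C^1$ topology \cite{Ri12}.

Shelukhin and Zhang \cite{SZ} proved $C^4$-generic existence when the action of $\pi_1(M)$ on some $\pi_m(M)$, $m\ge2$, has non-zero invariants or coinvariants. If there are also infinitely many conjugacy classes, their theorem covers all bumpy metrics. They raised the possibility of an extension to all non-aspherical manifolds, and pointed out an obstacle: the ring $\Z[\pi_1(M)]$ is often not Noetherian.

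Our main result, Theorem \ref{thm:open} with Corollary \ref{cor:generic}, gives this extension for generic metrics. We avoid the obstacle geometrically. We take a closed geodesic $c$ all of whose iterates minimize length, and enlarge the metric away from $c$, as is done in \cite{CM24} for Aubry--Mather minimizers. If no new closed geodesics appear, then the almost minimizing loops are confined to a bounded neighborhood of a single lift of $c$. This confinement is the new step. An infinite cyclic group acts cocompactly on that neighborhood, so the Noetherian argument of \cite{BH84} applies there, whatever $\pi_1(M)$ is.

We do not settle the generic problem for all aspherical manifolds. Corollary \ref{cor:rest} describes what remains.

\subsection{Main results}

Metrics are Riemannian, and smooth unless stated otherwise. A manifold is \emph{non-aspherical} if $\pi_m(M)\ne0$ for some $m\ge2$.

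\begin{thm}\label{thm:open}
Let $M$ be a closed non-aspherical manifold whose fundamental group has infinitely many conjugacy classes, and let $2\le r\le\infty$. Then the metrics with infinitely many closed geodesics contain a subset that is open and dense in the $C^r$ topology.
\end{thm}

\begin{cor}\label{cor:generic}
Let $M$ be any closed non-aspherical manifold, and let $2\le r\le\infty$. Then all metrics in a residual subset of the space of $C^r$ metrics on $M$ have infinitely many closed geodesics.
\end{cor}

\begin{proof}
The smooth metrics with infinitely many closed geodesics are $C^\infty$-dense. If $M$ is simply connected, this is proved in \cite{Ra94}. If some $b\ne1$ has two different positive powers that are conjugate, it follows from \cite[Theorem A]{BTZ81} and \cite{KT72}. In every other case there are infinitely many conjugacy classes, and Theorem \ref{thm:open} applies.

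Any finite collection of closed geodesics can be made non-degenerate by a $C^\infty$-small perturbation \cite{An82}, and they then persist under $C^2$-small perturbations. So for each $N$ the $C^r$ metrics with at least $N$ non-degenerate closed geodesics form an open and dense set. Intersect these sets.
\end{proof}

Call a prime closed geodesic \emph{taut} if each of its iterates is a shortest loop in its free homotopy class. Theorem \ref{thm:open} rests on the following statement.

\begin{thm}\label{thm:homoclinic}
Let $(M,g_0)$ be closed and non-aspherical, and let $c$ be a taut closed geodesic. There are arbitrarily $C^\infty$-small functions $f$ such that $c$ is a hyperbolic closed geodesic of $e^fg_0$ with a transverse homoclinic.
\end{thm}

\begin{rmk}
In \cite[Theorem A]{CM24} a transverse homoclinic is obtained for a closed geodesic that is minimal with respect to a non-zero class in $H^1(M;\R)$. Such a geodesic is taut and simple, and it exists only if $b_1(M)>0$. In Theorem \ref{thm:homoclinic}, $c$ may be null-homologous and may intersect itself. On the other hand, \cite{CM24} allows $M$ to be aspherical.
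\end{rmk}

Our third theorem concerns arbitrary metrics. Its proof combines arguments from \cite{BH84,Ta85} with a homotopy due to Bangert \cite{Ba80,BK83}.

\begin{thm}\label{thm:every}
Let $(M,g)$ be closed, with only finitely many closed geodesics. Let $a\in\pi_1(M)$ be the class of a taut closed geodesic; one exists if $\pi_1(M)$ has infinitely many conjugacy classes. Then for all $j\ge1$ the centralizer of $a^j$ is $\langle a\rangle$, and $1-a^j$ is an automorphism of $\pi_m(M)$ for all $m\ge2$.
\end{thm}

This removes the bumpiness assumption from \cite[Theorem 1]{SZ}, and the assumption on the Hurewicz map from the result of \cite{SZ} on arbitrary metrics.

\begin{cor}\label{cor:every}
Let $M$ be closed, with infinitely many conjugacy classes in $\pi_1(M)$. Suppose that for some $m\ge2$ the $\pi_1(M)$-module $\pi_m(M)$ has a non-zero invariant element, or a non-zero invariant homomorphism to an abelian group. Then every metric on $M$ has infinitely many closed geodesics.
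\end{cor}

\begin{proof}
For every $a$, the map $1-a$ fails to be injective in the first case and fails to be surjective in the second.
\end{proof}

\begin{exa}
Let $M=X\#Y$, where $\pi_1(X)$ has infinitely many conjugacy classes and $Y$ is simply connected but not a homotopy sphere. The first non-zero group $\pi_m(Y)$ has $m\le\dim Y-2$. Hence the collapse $M\to Y$ induces an invariant surjection $\pi_m(M)\to\pi_m(Y)$, and Corollary \ref{cor:every} applies. In \cite{RT22} this case was left open when $b_1(X)=0$.
\end{exa}

\begin{cor}\label{cor:rest}
Suppose that the conclusion of Corollary \ref{cor:generic} fails for a closed manifold $M$ of dimension at least two. Then $M$ is aspherical. Moreover, $\pi_1(M)$ is a non-cyclic torsion-free group, it is covered by the conjugates of finitely many cyclic subgroups, and its non-trivial elements have cyclic centralizers.
\end{cor}

\begin{proof}
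By Corollary \ref{cor:generic}, $M$ is aspherical, so $\pi_1(M)$ is torsion-free and not cyclic. The proof of that corollary shows two more things: some smooth metric has finitely many closed geodesics, and the positive powers of any $b\ne1$ are pairwise non-conjugate. By Lemma \ref{lem:taut} below, after conjugating $b$ we have $b^q=a^j$ for some $q,j\ge1$, where $a$ is the class of one of the finitely many taut closed geodesics. By Theorem \ref{thm:every}, the centralizer of $b$, and with it $b$ itself, lies in $\langle a\rangle$.
\end{proof}

\begin{rmk}
We know of no finitely presented group as in Corollary \ref{cor:rest}; compare \cite{RT22b}. Such a group cannot be residually finite \cite{BCEL}, linear, virtually solvable or acylindrically hyperbolic \cite{vPW1,vPW2}.

In the situation of the corollary, Proposition \ref{prop:contr} below shows that each $b\neq1$ preserves exactly one lift of a taut closed geodesic. Attach a cone to the universal cover along each such lift. The result is a contractible complex with finitely many orbits of cells. Each non-trivial cyclic subgroup fixes exactly one point of it, and non-cyclic subgroups fix none. So it is a finite classifying space for the family of virtually cyclic subgroups. Juan-Pineda and Leary \cite{JL06} conjectured that only virtually cyclic groups have one. Their conjecture would thus extend Corollary \ref{cor:generic} to all closed manifolds of dimension at least two.
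\end{rmk}

\section{Preliminaries}

\subsection{Stable length and taut geodesics}

Let $\pi_1(M)$ act on the universal cover $\tM$ by deck transformations. We identify $\pi_m(M)$ with $\pi_m(\tM)$ for $m\ge2$. The stable length
\[ \tau(b)=\lim_{k\to\infty}\frac{d(p,b^kp)}{k} \]
of $b\in\pi_1(M)$ does not depend on $p\in\tM$. It is invariant under conjugation, and satisfies $\tau(b^k)=|k|\tau(b)$ and $\tau(b)\le d(p,bp)$.

Let $c$ be a prime closed geodesic of length $\ell$, with a unit speed lift $\tc$. Let $a$ be the deck transformation with $a\tc(t)=\tc(t+\ell)$. If infinitely many iterates of $c$ are shortest in their classes, then $\tau(a)=\ell$. Conversely, if $\tau(a)=\ell$, then
\begin{equation}\label{eq:lower}
d(p,a^jp)\ge j\ell\qquad\text{for all } p\in\tM,\ j\ge1,
\end{equation}
so $c$ is taut and $\tc$ minimizes the distance between any two of its points.

\begin{lem}\label{lem:taut}
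If $(M,g)$ has finitely many closed geodesics, then any infinite set of free homotopy classes contains the class of an iterate of a taut closed geodesic.
\end{lem}

\begin{proof}
Choose a shortest loop in each class. Infinitely many of these loops are iterates of the same oriented prime closed geodesic, which is therefore taut.
\end{proof}

For the rest of this section fix a taut $c$, with $\ell$, $\tc$, $a$ as above. Let $P_j$ be the space of locally $W^{1,2}$ curves $\sigma:\R\to\tM$ with $\sigma(t+1)=a^j\sigma(t)$. It is connected, and it covers the component of the free loop space of $M$ that contains $c^j$. Put
\[ \|\sigma\|^2=\int_0^1|\dot\sigma|^2\,dt,\qquad P_j^C=\{\sigma\in P_j \;:\; \|\sigma\|<j\ell+C\}. \]
The length of one period of $\sigma$ lies between $j\ell$ and $\|\sigma\|$. We call $\sigma$ \emph{minimal} if $\|\sigma\|=j\ell$. A minimal curve is a minimizing geodesic line; an example is $c_j(t)=\tc(j\ell t)$. A path from $p$ to $a^jp$ of speed at most $1$ and duration less than $j\ell+C$ defines an element of $P_j^C$, by rescaling time.

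We say that $c$ \emph{has a gap} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] For each $C>0$ and all large $j$, no closed geodesic freely homotopic to $c^j$ has length in $(j\ell,j\ell+C]$.
\item[(G2)] For each $j$, only finitely many closed geodesics freely homotopic to $c^j$ have length $j\ell$.
\end{enumerate}

\begin{lem}\label{lem:gap}
If $(M,g)$ has finitely many closed geodesics, then $c$ has a gap.
\end{lem}

\begin{proof}
Only (G1) needs proof. Suppose that $\eta^q$ is freely homotopic to $c^j$, where $\eta$ is prime, of length $L$ and class $b$. Then $q\tau(b)=j\ell$, so the length of $\eta^q$ exceeds $j\ell$ by $q(L-\tau(b))$. The pair $(L,\tau(b))$ takes finitely many values, and $q\ge j\ell/L$. Thus the excess is either zero or at least a fixed positive multiple of $j$.
\end{proof}

\subsection{Almost minimal loops and homotopy groups}

The next lemma is a form of Bangert's homotopy \cite{Ba80,BK83}. A family of curves in $P_j$ is called smooth if it is jointly smooth in the parameters and in $t\in[0,1]$.

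\begin{lem}\label{lem:stair}
Let $Z$ be a cube or a point. Let $\gamma:[0,1]\times Z\to P_j$ be a smooth family such that all $\gamma_{0,z}$ and $\gamma_{1,z}$ are minimal. Then there is $C$ such that for every $q\ge1$ there is a continuous family $\gamma^q:[0,q]\times Z\to P_{jq}^C$ with these properties:
\begin{enumerate}
\item $\gamma^q_{0,z}(t)=\gamma_{0,z}(qt)$ and $\gamma^q_{q,z}(t)=\gamma_{1,z}(qt)$;
\item $\gamma^q_{s,z}(0)=\gamma_{\min(s,1),z}(0)$;
\item if $\gamma_{s,z}=c_j$ for some $z$ and all $s$, then each $\gamma^q_{s,z}$ is a reparametrization of $\tc$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u(s,z)=\gamma_{s,z}(0)$. Choose $K>0$ with
\[ |\partial_su|\le K,\qquad |\dot\gamma_{s,z}|\le T(s):=j\ell+K\min(s,1-s). \]
For $s\in[0,q]$ put $s_i=\max(0,\min(1,s-i))$ for $0\le i<q$, and $s_q=s_0$. For $i=0,\dots,q-1$ in turn, run along $a^{ij}\gamma_{s_i,z}|_{[0,1]}$ in time $T(s_i)$, and then along $a^{(i+1)j}u(\cdot,z)$ from $s_i$ to $s_{i+1}$ in time $K|s_i-s_{i+1}|$.

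This path goes from $u(s_0,z)$ to $a^{jq}u(s_0,z)$ with speed at most $1$. At most one of $s_0,\dots,s_{q-1}$ lies in $(0,1)$, and $\sum|s_i-s_{i+1}|\le2$. So its duration is less than $jq\ell+3K$, and we take $C=3K$. The family is continuous in $W^{1,2}$, since its velocities are bounded and vary continuously almost everywhere.
\end{proof}

\begin{prop}\label{prop:contr}
Suppose that $c$ has a gap. Then:
\begin{enumerate}
\item for every $j$, the only minimal curves in $P_j$ are the shifts $c_j(\cdot+s)$;
\item for each $C>0$, the space $P_j^C$ is weakly contractible for all large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $C$ and let $j$ be large. Consider the image of $P_j^C$ in the free loop space. By (G1) and (G2), the only critical points of the energy in this sublevel set are the minima, and they form finitely many circles. By the Palais--Smale condition, the negative gradient flow moves any compact subset into an arbitrarily small tubular neighborhood of these circles, and it fixes the circles. So their inclusion into the sublevel set is a weak homotopy equivalence. Passing to the cover, each component of $P_j^C$ is weakly equivalent to the line of shifts of one minimal curve, and contains no other minimal curve.

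Now let $j$ be arbitrary, and join two minimal curves in $P_j$ by a smooth path. By Lemma \ref{lem:stair}, their $q$-th iterates lie in the same component of $P_{jq}^C$, with $C$ independent of $q$. Taking $q$ large, we see that the two curves differ by a shift. This proves (1). It also shows that $P_j^C$ is connected for large $j$, which gives (2).
\end{proof}

\begin{prop}\label{prop:div}
Suppose that $c$ has a gap. Let $m\ge2$, and let $u:(I^m,\partial I^m)\to(\tM,\tc(0))$ be smooth, where $I=[0,1]$. There is $C$ such that for all large $j$:
\begin{enumerate}
\item $[u]\in(1-a^j)\pi_m(\tM)$;
\item $[u]\in(1-a^j)H_m(Y;\Z)$ for every $\langle a\rangle$-invariant subset $Y\subset\tM$ that contains all curves of $P_j^C$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $I^m=I\times I^{m-1}$, choose $K>\max|\partial_su(s,z)|$, and put $C=K+1$. For $z\in I^{m-1}$, run along $u(\cdot,z)$ in time $K$ and then along $\tc|_{[0,j\ell]}$. This defines a map
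\[ S^{m-1}=I^{m-1}/\partial I^{m-1}\longrightarrow P_j^C. \]
For large $j$ it extends to a map $F:D^m\to P_j^C$, by Proposition \ref{prop:contr}.

Consider $D^m\times I\to\tM$, $(w,t)\mapsto F(w)(t)$. On $D^m\times\{0\}$ it is constant along the boundary, so it defines a sphere $y$. On $D^m\times\{1\}$ it defines $a^jy$. On $S^{m-1}\times I$ it defines a sphere homotopic to $u$, because the part along $\tc$ does not depend on $z$. Hence $[u]=\pm(1-a^j)[y]$, both in $\pi_m(\tM)$ and in $H_m(Y;\Z)$.
\end{proof}

\section{Proofs of the main results}

\subsection{Arbitrary metrics}

\begin{proof}[Proof of Theorem \ref{thm:every}]
The existence of a taut geodesic follows from Lemma \ref{lem:taut}. Any taut $c$ has a gap, by Lemma \ref{lem:gap}. If $h$ commutes with $a^j$, then $hc_j$ is minimal in $P_j$, so it is a shift of $c_j$. Since $c$ is prime, $h\in\langle a\rangle$.

By Proposition \ref{prop:div}, each $x\in\pi_m(\tM)$ lies in the image of $1-a^{jq}$ for large $q$. That image is contained in the image of $1-a^j$, so $1-a^j$ is surjective.

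Finally, suppose that $a^jx=x$. Then there is a smooth family $\gamma:I\times I^{m-1}\to P_j$, equal to $c_j$ on the boundary, whose evaluation at $t=0$ represents $x$. Apply Lemma \ref{lem:stair}. The boundary of the family $\gamma^q$ lies in the set of curves $\tc\circ\psi\in P_{jq}^C$ with $\psi(0)=0$, and this set is convex in $\psi$. Capping off the boundary inside it gives a map $S^m\to P_{jq}^C$ whose evaluation at $t=0$ still represents $x$. For large $q$ this map is null-homotopic by Proposition \ref{prop:contr}, so $x=0$.
\end{proof}

\subsection{Confinement}

Let $c$ be taut for $g_0$. Choose a smooth function $\rho\ge0$ whose zero set is exactly the image of $c$, and put $g=e^\rho g_0$. Then $c$ is a taut closed geodesic of $g$ with the same length $\ell$. Lengths $L$, distances $d$, closed neighborhoods $N_R$ and the spaces $P_j^C$ now refer to $g$, and we write $L_0$, $d_0$ for $g_0$.

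A loop $\eta$ freely homotopic to $c^j$ has $L_0(\eta)\ge j\ell$. Therefore
\begin{equation}\label{eq:rho}
\int_\eta\big(1-e^{-\rho/2}\big)\,ds=L(\eta)-L_0(\eta)\le L(\eta)-j\ell .
\end{equation}
In particular, a closed geodesic of length $j\ell$ in this class lies in the image of $c$. So (G2) holds for $g$.

\begin{prop}\label{prop:conf}
Suppose that $c$ has a gap for $g$. Then for each $C>0$ there is $R$ such that, for all large $j$, every curve in $P_j^C$ lies in $N_R(\tc)$.
\end{prop}

\begin{proof}
Fix $C$. The translates of $\tc(\R)$ under $\pi_1(M)$ will be called \emph{axes}. They form a locally finite family, and their union is the zero set of $\rho$ in $\tM$. An \emph{arc} is the restriction of some $\sigma\in P_j^C$ to an interval of length at most $1$, that is, to at most one period. The constants in the first three steps do not depend on $j$.

\medskip
\emph{Step 1: there are $K$ and $D$ such that every arc splits into at most $K$ consecutive pieces, each lying in $N_D(H)$ for some axis $H$.}

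Define the \emph{defect} of a path $\beta$ with endpoints $p,p'$ to be $L(\beta)-d_0(p,p')\ge0$. By \eqref{eq:lower} for $g_0$ and the triangle inequality, non-overlapping parts of an arc have total defect less than $C$. In particular
\begin{equation}\label{eq:quasi}
L(\beta)\le d(p,p')+C\qquad\text{for every arc }\beta.
\end{equation}

By local finiteness and cocompactness there is $\delta\in(0,1)$ such that unit speed segments of length $1$ on different axes are never uniformly $2\delta$-close. There is also $\varepsilon>0$ such that every unit speed path of length $2$ and defect less than $\varepsilon$ is uniformly $\delta$-close to a unit speed segment of an axis. Indeed, let $\beta$ be a uniform limit of such paths with defects tending to zero. Its endpoints are at $d_0$-distance $2$, so $2\le L_0(\beta)\le L(\beta)\le2$. Thus $\beta$ is a $g_0$-minimizing segment on which $\rho$ vanishes, and so it lies on one axis.

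Parametrize an arc by arclength on $[0,L]$. Call an integer $i\in[0,L-2]$ bad if the restriction to $[i,i+2]$ has defect at least $\varepsilon$, and good otherwise. At most $2C/\varepsilon$ integers are bad, and consecutive good integers determine the same axis. Cut the arc at $i$ and $i+1$ for each bad $i$, and split off a final piece of length at most $2$. Every piece either stays within $\delta$ of one axis or has length at most $2$. So we can take $K=\lceil4C/\varepsilon\rceil+2$ and $D=\diam M+2$.

\medskip
\emph{Step 2: different axes diverge.}

Suppose that $a^jH=H$ for an axis $H$ and some $j\ge1$. Then $a^j$ acts on the minimizing line $H$ without fixed points, hence as a translation, and the translation length is $\tau(a^j)=j\ell$. So $H$ defines a minimal curve in $P_j$, and $H=\tc(\R)$ by Proposition \ref{prop:contr}.

If $N_R(\tc)\cap N_R(H)$ is unbounded, then $a^iH$ meets a fixed compact set for infinitely many $i$. By local finiteness $H$ is invariant under a non-trivial power of $a$, so $H=\tc(\R)$. Up to deck transformations there are finitely many pairs of axes within distance $2R$ of each other. Hence there is a function $\Delta$ with
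\begin{equation}\label{eq:div}
\diam\big(N_R(H)\cap N_R(H')\big)\le\Delta(R)\qquad\text{for all axes }H\ne H'.
\end{equation}
By \eqref{eq:quasi}, an arc in such an intersection has length at most $F(R):=\Delta(R)+C$.

\medskip
\emph{Step 3: chains of maximal size.}

A \emph{$\lambda$-run along $H$} is an arc of length at least $\lambda$ contained in $N_D(H)$. A \emph{$\lambda$-chain of size $k\ge1$} in $\sigma\in P_j^C$ is a sequence of non-overlapping $\lambda$-runs $\alpha_i$ of $\sigma$ along axes $H_i$, $i\in\Z$, occurring in this order, such that
\[ H_i\ne H_{i+1},\qquad H_{i+k}=a^jH_i, \]
and $\alpha_{i+k}$ is $\alpha_i$ shifted by one period.

If $\lambda>F(D)$, then $k\le2K$. To see this, apply Step 1 to the period that starts with $\alpha_1$. Fewer than $K$ of the runs contain a cut point in their interior. A piece that contains $\alpha_i$ must have axis $H_i$, so no piece contains two runs.

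Fix $j_0$ such that $P_j^C$ is connected for all $j\ge j_0$. Let $k(\lambda)$ be the largest size of a $\lambda$-chain in any curve of $\bigcup_{j\ge j_0}P_j^C$, or zero if there is none. This is a non-increasing integer-valued function of $\lambda>F(D)$. So it has a constant value $k$ for $\lambda\ge\lambda_0$, where we may take $\lambda_0>F(D)$. Put $R=D+K\lambda_0$, and call a piece \emph{long} if its length is at least $\lambda_0$.

Suppose that $k=0$. By Step 2, a long piece along an axis other than $\tc(\R)$ would give a chain of size one. If $j\ge j_0$ and $j\ell\ge K\lambda_0$, every period contains a long piece, and the other pieces have total length at most $K\lambda_0$. So every curve of $P_j^C$ lies in $N_R(\tc)$, as required. It remains to exclude $k\ge1$.

\medskip
\emph{Step 4: a chain of maximal size cannot be deformed away.}

Assume that $k\ge1$, and choose
\[ \lambda>C+2\Delta(R+1)+K\max\big(\lambda_0,F(R+1)\big). \]
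Take $j\ge j_0$ and a curve $\sigma_0\in P_j^C$ with a $\lambda$-chain of size $k$. Denote its axes by $H_i$. Let $\mathcal S\subset P_j^C$ be the set of curves that have a $\lambda_0$-chain of size $k$ along these same axes.

Let $\sigma\in\mathcal S$, with chain $(\alpha_i)$. We claim that there are increasing times $t_i$, with $t_{i+k}=t_i+1$, such that
\begin{equation}\label{eq:follow}
\sigma|_{[t_i,t_{i+1}]}\text{ contains }\alpha_i\text{ and lies in }N_R(H_i).
\end{equation}
Apply Step 1 to the arc between $\alpha_i$ and $\alpha_{i+1}$. It has no long piece along an axis other than $H_i$ and $H_{i+1}$. Nor does it have a long piece along $H_{i+1}$ followed by one along $H_i$. In either case, inserting these pieces periodically would give a $\lambda_0$-chain of size greater than $k$. Let $t_{i+1}$ be the starting time of the first long piece along $H_{i+1}$, or that of $\alpha_{i+1}$ if there is none. The pieces that are not long have total length at most $K\lambda_0$, so \eqref{eq:follow} follows.

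Apply the claim to $\sigma_0$ and its $\lambda$-chain, and let $p_i$ be the resulting points $\sigma_0(t_i)$. Then $p_i\in N_R(H_{i-1})\cap N_R(H_i)$, and $d(p_i,p_{i+1})\ge\lambda-C$ by \eqref{eq:quasi}.

Now let $\sigma\in\mathcal S$ be arbitrary, with its own times $t_i$. Let $\sigma'\in P_j^C$ be at uniform distance at most $1$ from $\sigma$. Then $\sigma'([t_i,t_{i+1}])\subset N_{R+1}(H_i)$. By \eqref{eq:div}, $d(\sigma'(t_i),p_i)\le\Delta(R+1)$. Therefore
\[ L\big(\sigma'|_{[t_i,t_{i+1}]}\big)\ge\lambda-C-2\Delta(R+1)>K\max\big(\lambda_0,F(R+1)\big). \]
By Step 1, this arc has a long piece of length greater than $F(R+1)$ in some $N_D(H)$. The piece also lies in $N_{R+1}(H_i)$, so $H=H_i$. Choosing these pieces periodically shows that $\sigma'\in\mathcal S$.

Thus $\mathcal S$ is non-empty, open and closed in the connected space $P_j^C$, and so $c_j\in\mathcal S$. Then $c_j$, which lies on $\tc(\R)$, has runs of length greater than $F(D)$ along both $H_1$ and $H_2$. This forces $H_1=\tc(\R)=H_2$, a contradiction.
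\end{proof}

\begin{prop}\label{prop:nogap}
If $M$ is non-aspherical, then $c$ does not have a gap for $g$.
\end{prop}

\begin{proof}
Suppose that it does. By the Hurewicz theorem there are $m\ge2$ and a smooth sphere $u$, based at $\tc(0)$, with $[u]\ne0$ in $H_m(\tM;\Z)$. Take $C$ from Proposition \ref{prop:div}, and then $R$ from Proposition \ref{prop:conf}.

Lift a triangulation of $M$ to $\tM$, and let $Y$ be the union of the closed simplices that meet $N_R(\tc)$. Then $Y$ has finitely many $\langle a\rangle$-orbits of simplices. So $V=H_m(Y;\Z)$ is a finitely generated module over the Noetherian ring $A=\Z[a,a^{-1}]$. The class $x=[u]\in V$ is non-zero, and $x\in(1-a^j)V$ for all large $j$.

Choose a maximal ideal $\mathfrak m\subset A$ containing the annihilator of $x$. By Krull's intersection theorem, $x\notin\mathfrak m^nV$ for some $n$. The ring $A/\mathfrak m^n$ is finite, so $1-a^j\in\mathfrak m^n$ for infinitely many $j\ge1$. This is a contradiction.
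\end{proof}

\subsection{Homoclinics}

We use the following formula twice. Suppose that $\varphi\ge0$ vanishes along a geodesic of a metric $g'$. Then the curve remains a geodesic of $e^\varphi g'$, and the index forms on normal vector fields $X$ are related by
\begin{equation}\label{eq:index}
I_{e^\varphi g'}(X)=I_{g'}(X)+\frac12\int\Hess\varphi(X,X)\,dt .
\end{equation}
The first and last steps of the next proof are standard; compare \cite{CM24} and the perturbation result of Petroll described in \cite{BW02}.

\begin{proof}[Proof of Theorem \ref{thm:homoclinic}]
Choose $\rho$ as above, arbitrarily $C^\infty$-small, with Hessian positive definite in the normal directions at some point of $c$. Let $g=e^\rho g_0$.

\emph{The geodesic $c$ is hyperbolic for $g$.} Otherwise there is a non-zero complex normal Jacobi field $J$ along $c$ with $J(t+\ell)=\omega J(t)$ and $|\omega|=1$. Let $\psi$ be a cutoff function equal to $1$ on $[0,T]$, with $\int\dot\psi^2$ bounded independently of $T$. Then $I_g(\psi J)=\int\dot\psi^2|J|^2$ is bounded. But $I_{g_0}\ge0$ along the minimizing line $\tc$, and the last term of \eqref{eq:index} grows linearly in $T$. This is a contradiction.

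\emph{Connecting orbits exist.} Let $O^+$ and $O^-$ be the periodic orbits in the unit tangent bundle given by $c$ and its reverse. Choose disjoint compact neighborhoods $U^\pm$ such that $O^\pm$ is the only full orbit in $U^\pm$.

Since (G2) holds, Proposition \ref{prop:nogap} says that (G1) fails. So there are $C$, integers $j_\nu\to\infty$, and unit speed closed geodesics $\eta_\nu$ freely homotopic to $c^{j_\nu}$ with lengths in $(j_\nu\ell,j_\nu\ell+C]$. No $\eta_\nu$ is an iterate of $c$ or of its reverse, because the length of such an iterate equals the stable length of its class. Hence each $\dot\eta_\nu$ has a point outside $U^+\cup U^-$. By \eqref{eq:rho}, any limit $\zeta$ of shifts of the $\eta_\nu$ satisfies $\int_\zeta(1-e^{-\rho/2})\,ds\le C$. So $\dot\zeta$ converges to $O^+$ or to $O^-$ in each time direction.

Taking a limit at points outside $U^+\cup U^-$ gives such a geodesic $\zeta_1$, whose orbit is different from $O^\pm$. Let $O\in\{O^+,O^-\}$ be its forward limit, and $U$ the corresponding neighborhood. The orbits $\dot\eta_\nu$ follow $\dot\zeta_1$ into the interior of $U$, stay there for a time tending to infinity, and then leave. Taking a limit at the exit points gives a geodesic $\zeta_2$, with orbit different from $O^\pm$, whose backward limit is $O$.

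If $\zeta_1$ or $\zeta_2$ is homoclinic, we keep only that one, reversing it if necessary so that it is homoclinic to $O^+$. Otherwise they form a heteroclinic cycle between $O^+$ and $O^-$. In that case their images are different, since reversing a connection from $O^+$ to $O^-$ gives again a connection from $O^+$ to $O^-$.

\emph{The connections can be made transverse.} Let $\zeta$ be one of them. By hyperbolicity, the Jacobi operator on square-integrable normal fields along $\zeta$ is self-adjoint and Fredholm. The connection is transverse exactly when this operator has trivial kernel.

Outside any neighborhood of $c$, our one or two connections lie in finitely many compact geodesic arcs, which meet in finitely many points. So there is a point of $\zeta$, not on $c$, through which they pass only once. Choose $\varphi\ge0$ supported near that point, vanishing on $\zeta$, and with Hessian positive definite in the normal directions at that point. Replacing $g$ by $e^{s\varphi}g$ changes nothing near $c$ or along the other connection. By \eqref{eq:index}, it adds to the index form of $\zeta$ a multiple $s$ of a form that is positive definite on the kernel. For small $s>0$ the kernel is therefore trivial.

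We do this for each connection. In the heteroclinic case, the inclination lemma then yields a transverse homoclinic to $O^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $\mathcal F$ be the set of metrics with finitely many closed geodesics. We show that $\mathcal F$ is nowhere dense. Suppose that a $C^r$-open set $\mathcal V$ contains some $g_0\in\mathcal F$. By Lemma \ref{lem:taut}, $g_0$ has a taut closed geodesic. By Theorem \ref{thm:homoclinic}, $\mathcal V$ contains a metric with a transverse homoclinic to a hyperbolic closed geodesic. Such a homoclinic persists under $C^2$-small changes of the metric, and it gives infinitely many periodic orbits by the Birkhoff--Smale theorem. Thus every non-empty open set contains a non-empty open subset disjoint from $\mathcal F$.
\end{proof}

\end{document}
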